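\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumerate}
\usepackage[a4paper,margin=2.7cm]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem*{problem}{Problem}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CA}{\mathcal A}
\newcommand{\CC}{\mathcal C}
\newcommand{\CD}{\mathcal D}
\newcommand{\CE}{\mathcal E}
\newcommand{\CH}{\mathcal H}
\newcommand{\CL}{\mathcal L}
\newcommand{\CP}{\mathcal P}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fg}{\mathfrak g}
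\newcommand{\mob}{\boldsymbol\mu}
\newcommand{\ve}{\varepsilon}
\newcommand{\e}{\mathrm e}
\newcommand{\one}{\mathbf 1}
\newcommand{\AP}{\mathrm{AP}}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Sparse arithmetic sets]{Linear equations and multiple ergodic theorems for sparse arithmetic sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We obtain an asymptotic count for every system of linear forms of finite complexity in the integers up to $N$ with no prime factor larger than $y$, once $y$ exceeds a fixed power of $\log N$. It follows that Szemer\'edi's theorem holds inside these sets, whose density can be a negative power of $N$, and that polynomial multiple recurrence and mean convergence hold along them when $\log y/\log\log N\to\infty$. These results come from a structure theorem for sparse multiplicative functions, proved without the inverse theorem for the Gowers norms. Given the recently announced zero-free half-plane for Dirichlet $L$-functions, we also show that, for some $c=c(k)>0$ and large $y$, any $y^{1-c}$ primes below $y$ generate a semigroup that contains a $k$-term arithmetic progression.
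\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Introduction}
Let $T_1,\dots,T_\ell$ be commuting invertible measure preserving transformations of a probability space $(X,\mathcal X,\mu)$, let $F_1,\dots,F_m\in L^\infty(\mu)$, and let $p_{i,j}\colon\Z\to\Z$ be polynomials. M.~Walsh~\cite{W12} proved that the Ces\`aro averages of
\begin{equation}\label{E:V}
V_n:=\prod_{j=1}^m T_1^{p_{1,j}(n)}\cdots T_\ell^{p_{\ell,j}(n)}F_j
\end{equation}
converge in $L^2(\mu)$. By the theorem of V.~Bergelson and A.~Leibman~\cite{BL96}, the limit has positive integral if the polynomials vanish at $0$ and all the $F_j$ are the indicator of one set of positive measure. N.~Frantzikinakis and B.~Host~\cite{FH17b} showed that both facts survive when $n$ is confined to a suitable level set of a multiplicative function, such as the integers with an even number of prime factors. The reason is that these sets are Gowers uniform, by the structure theorem of~\cite{FH17a}. Uniformity also determines the number of linear patterns inside such a set.

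That theory measures errors against the length of the interval, so it needs positive density. L.~Matthiesen~\cite{Ma20} counted linear patterns for a large class of multiplicative functions with mean values of logarithmic size. We ask whether multiplicativity still forces uniformity when the density is a negative power of $N$. The test case is the set of smooth numbers
$$
S(N,y):=\{n\le N\colon p\mid n\Rightarrow p\le y\},\qquad \Psi(N,y):=|S(N,y)|,
$$
which has $N^{1-1/\kappa+o(1)}$ elements when $y=(\log N)^\kappa$ and $\kappa>1$.

Patterns governed by the circle method are understood in this range. J.~Lagarias and K.~Soundararajan~\cite{LS12} counted smooth solutions of $a+b=c$ under the generalized Riemann hypothesis. A.~Harper~\cite{Ha16} did so unconditionally for large $\kappa$, and proved Roth's theorem in $S(N,y)$. Much less was available for other patterns, starting with progressions of length four. A.~Lachand~\cite{La17} treated $y\ge N^\ve$. L.~Matthiesen and M.~Wang~\cite{MW} proved orthogonality to nilsequences for $y\ge(\log N)^\kappa$, but their count of linear patterns requires $y>N^{1/\sqrt{\log_9N}}$, where $\log_9$ is the nine-fold iterated logarithm.

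We reach the range $y\ge(\log N)^\kappa$ for all patterns of finite complexity. Here are two model results.

\begin{theoremA}
For every $k\ge3$ there is $\kappa>0$ with the following property. If $\delta>0$, $N\ge N_0(k,\delta)$ and $y\ge(\log N)^\kappa$, then every subset of $S(N,y)$ with at least $\delta\Psi(N,y)$ elements contains a non-trivial $k$-term arithmetic progression.
\end{theoremA}

\begin{theoremB}
Suppose that $y=y(N)\le N^{1/4}$ and $\log y/\log\log N\to\infty$. Then
\begin{equation}\label{E:uniform}
\lim_{N\to\infty}\Big\|\frac N{\Psi(N,y)}\one_{S(N,y)}-1\Big\|_{U^s[N]}=0\quad\text{for every }s\in\N,
\end{equation}
and for every sequence of the form \eqref{E:V} we have, in $L^2(\mu)$,
$$
\lim_{N\to\infty}\frac1{\Psi(N,y)}\sum_{n\in S(N,y)}V_n=\lim_{N\to\infty}\frac1N\sum_{n=1}^NV_n .
$$
\end{theoremB}

In particular, the parameter in the multidimensional polynomial Szemer\'edi theorem can be taken in any fixed shift of these sets. The growth condition in Theorem~B is sharp: for $y=(\log N)^\kappa$ the proportion of even numbers in $S(N,y)$ tends to $2^{-1+1/\kappa}$.

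Both theorems follow from an asymptotic formula. A \emph{$(d,k,L)$-system at scale $N$} consists of a convex set $\Omega\subset[-N,N]^d$ and non-constant affine forms $\psi_1,\dots,\psi_k\colon\Z^d\to\Z$ with $\psi_i(\Omega)\subset(0,N]$, whose linear parts are pairwise linearly independent and have coefficients bounded by $L$. Define $\alpha=\alpha(N,y)$ by $\sum_{p\le y}\log p/(p^\alpha-1)=\log N$. For $y=(\log N)^\kappa$ we have $\alpha\to1-1/\kappa$. On the ring $\mathcal O_p$ of $p$-adic integers consider the probability density
$$
\nu_p(x):=\frac{1-p^{-\alpha}}{1-p^{-1}}\,|x|_p^{\alpha-1}.
$$

\begin{theoremC}
For all $d,k\in\N$ there is $\kappa>0$ such that the following holds for every fixed $L$. Uniformly for $(\log N)^\kappa\le y\le N^{1/4}$ and for all $(d,k,L)$-systems at scale $N$,
$$
\big|\{n\in\Omega\cap\Z^d\colon\psi_1(n),\dots,\psi_k(n)\in S(N,y)\}\big|
=\Big(\frac{\Psi(N,y)}N\Big)^k\Big(\beta_\infty\prod_p\beta_p+o(N^d)\Big),
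$$
where
$$
\beta_\infty:=\int_\Omega\prod_{i=1}^k\alpha\Big(\frac{\psi_i(x)}N\Big)^{\alpha-1}dx,\qquad
\beta_p:=\int_{\mathcal O_p^d}\prod_{i=1}^k\nu_p(\psi_i(x))\,dx .
$$
The product $\prod_p\beta_p$ lies between two positive constants, and tends to $1$ if $\alpha\to1$.
\end{theoremC}

Larger $y$ are covered by~\cite{La17}. The lower bound on $y$ is optimal apart from the value of $\kappa$. Indeed, the expected number of $k$-term progressions is $N^{2-k/\kappa+o(1)}$, and for $\kappa<k-1$ the progressions $n,2n,\dots,kn$ already exceed it.

The proof meets two difficulties. The first is that the inverse theorem for the Gowers norms, even in the quasipolynomial form of~\cite{LSS24}, applies to sets this sparse only in the presence of a pseudorandom majorant (see~\cite{GT10,TW26}), and we know of none for $S(N,y)$. We replace it by an estimate with polynomial losses for bilinear sums of multiple correlation sequences (Proposition~\ref{P:bilinear}).

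The second is that a loss polynomial in the density is still a power of $N$. One application of the estimate therefore only replaces $\one_{S(N,y)}$ by an approximant built from moduli up to a power of $N$. We apply it again at every dyadic level $R$ below that. Up to logarithms, the approximant of level $R$ exceeds the density by a factor $R^{O(1-\alpha)}$, while consecutive approximants differ in Gowers norm by $R^{-c}$ times the density. For $\alpha$ near $1$ the errors are summable, and we can descend to a power of $\log N$. A similar balance of growth and decay was used for fractal measures and three-term progressions by I.~{\L}aba and M.~Pramanik~\cite{LP09}.

\subsection{Results for general multiplicative functions}
The descent uses no information on the distribution of primes in progressions, and applies to the following class.

\begin{definition}
Let $\mathcal M_y$ be the set of completely multiplicative $f\colon\N\to\C$ with $|f|\le1$ and $f(p)=0$ for all primes $p>y$. For $R\ge2$ the \emph{approximant of level $R$} is
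\begin{equation}\label{E:fR}
f_R(n):=\sum_{q\le R}\sum_{m\ge1}\frac{f(m)}m\,K_R\Big(\log\frac nm\Big)\,c_q(n-m),
\end{equation}
where $c_q$ is the Ramanujan sum and $K_R(v):=R\max(1-R|v|,0)$. For $\sigma>0$ we put
$$
Z:=\prod_p\big(1-|f(p)|p^{-\sigma}\big)^{-1},\qquad \CD:=N^{\sigma-1}Z,\qquad \CL:=y^{1-\sigma}\log N .
$$
\end{definition}

Thus $\CD$ is Rankin's upper bound for the mean of $|f|$ on $[N]$. The function $f_R$ is a relative of the structured component in~\cite{FH17a} and of Heath-Brown's approximant to the primes~\cite{HB85}.

\begin{theorem}[Structure theorem]\label{T:structure}
For all $d,k,s,\gamma\in\N$ there are $c,C>0$ such that the following holds for large $N$. Let $2\le y\le N^{1/4}$, $f\in\mathcal M_y$, $1-c\le\sigma\le1$ and $2\le R\le N^c$. Then:
\begin{enumerate}[(i)]
\item $\norm{f_R}_{L^\gamma[N]}\ll\CD\CL^CR^{13(1-\sigma)}$.
\item $\norm{f-f_R}_{U^s[N]}\ll\CD\CL^CR^{-c}$.
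\item For every $(d,k,L)$-system at scale $N$ and every residue class $\mathcal R$, to any modulus,
$$
\sum_{n\in\Omega}\prod_{i=1}^k(f\one_{\mathcal R})(\psi_i(n))
=\sum_{n\in\Omega}\prod_{i=1}^k(f_R\one_{\mathcal R})(\psi_i(n))+O_L\big(N^d\CD^k\CL^CR^{-c}\big).
$$
\end{enumerate}
\end{theorem}

\begin{remark}
The errors are proportional to the appropriate power of $\CD$, however small this is. Because of the factor $\CL^C$, the theorem does not contain the one in~\cite{FH17a}.
\end{remark}

Our last application concerns arbitrary sets of primes. It uses the following statement.
\begin{equation}\tag{H}
\text{There is $\theta_0<1$ such that no Dirichlet $L$-function vanishes in $\Re s>\theta_0$.}
\end{equation}
A proof with $\theta_0=7/8$ is given in the preprint~\cite{OAI26}; see also~\cite{Liu26}. Since this work is so recent, we keep (H) as a hypothesis. None of our other results depends on it.

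\begin{theorem}\label{T:semigroup}
Assume \textup{(H)}. For every $k\ge3$ there is $c>0$ such that, if $y$ is large and $\CP$ is any set of at least $y^{1-c}$ primes up to $y$, then the multiplicative semigroup generated by $\CP$ contains at least $\exp(y^c)$ progressions $n,n+h,\dots,n+(k-1)h$ with $h\ge1$ and $(n,h)=1$.
\end{theorem}

By translating Behrend's set one sees that $\CP$ itself need not contain a progression of length three.

\subsection{An open problem}
We have not computed the exponents, which are poor, and the rate in Theorem~C is ineffective because Lemma~\ref{L:smooth}(iv) uses Siegel's theorem. We do not address the pointwise convergence problem posed in~\cite{FH17b}. The discussion after Theorem~C suggests a different question.

\begin{problem}
Does Theorem~C hold for $k$-term progressions with every $\kappa>k-1$?
\end{problem}

\subsection{Notation and conventions}
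We write $[N]:=\N\cap[1,N]$, $\Z_N:=\Z/N\Z$, $\e(x):=\exp(2\pi ix)$ and $\norm x:=d(x,\Z)$. Averages are denoted by $\E$. The M\"obius, Euler and divisor functions are $\mob,\phi,\tau$. The largest and smallest prime factors of $n$ are $P^+(n)$ and $P^-(n)$, with $P^-(1)=\infty$. We put
$$
\norm F_{L^\gamma[N]}:=\big(\E_{n\in[N]}|F(n)|^\gamma\big)^{1/\gamma},\qquad
\norm F_{\AP[N]}:=\max_P\frac1N\Big|\sum_{n\in P}F(n)\Big|,
$$
where $P$ runs over the arithmetic progressions in $[N]$. The positive constants $c,C$ may change from line to line. When a parameter $\delta\in(0,1/2]$ is in use, $X\gtrsim Y$ and $Y\lesssim X$ mean $X\ge\delta^CY$.

\section{Main ingredients}

\subsection{The relative Szemer\'edi theorem}

\begin{theorem}[Conlon, Fox, Zhao~\cite{CFZ15}]\label{T:CFZ}
Let $k\ge3$ and $\delta>0$. As $M\to\infty$ through primes, suppose that $\nu\colon\Z_M\to[0,\infty)$ satisfies $\E_{x\in\Z_M^{2k}}\prod_\psi\nu(\psi(x))=1+o(1)$ whenever $\psi$ runs over a subfamily of the forms
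$$
\sum_{i\ne j}(j-i)x_i^{(\omega_i)},\qquad j\in[k],\quad \omega\in\{0,1\}^{[k]\setminus\{j\}}.
$$
If $0\le g\le\nu$ and $\E g\ge\delta$, then $\E_{x,h}\prod_{i=0}^{k-1}g(x+ih)\ge c(k,\delta)-o(1)$, where $c(k,\delta)>0$.
\end{theorem}

\subsection{Gowers norms and estimates}
Let $\Delta_hF(x):=F(x+h)\overline{F(x)}$, and let $\Delta_h:=\Delta_{h_1}\cdots\Delta_{h_s}$ for a tuple $h$. On a finite abelian group, $\norm F_{U^s}^{2^s}:=\E_{x,h}\Delta_hF(x)$; see~\cite{Go01} and \cite[Appendix~B]{GT10} for the basic properties. We set $\norm F_{U^s[N]}:=\norm{F\one_{[N]}}_{U^s(\Z_{2N})}$. Its $2^s$-th power equals $(2N)^{-s-1}\sum\Delta_h(F\one_{[N]})(x)$, summed over $\Z^{s+1}$, and $\norm F_{U^s[N]}\le\norm F_{L^{2^s}[N]}$.

We use the \emph{box inequality}: if $b_i$ is bounded by $1$ and does not depend on $h_i$, then
\begin{equation}\label{E:box}
\Big|\E_{h_1,\dots,h_r}u(h)\prod_{i=1}^rb_i(h)\Big|^{2^r}\le\E_{h^0,h^1}\prod_{\omega\in\{0,1\}^r}\mathsf C^{r-|\omega|}u(h^\omega).
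\end{equation}
Here $h^\omega=(h_i^{\omega_i})_i$ and $\mathsf C$ is conjugation. If $u(h)=F(x+h_1+\dots+h_r)$, the right side is $\norm F_{U^r}^{2^r}$.

The next two lemmas are versions for unbounded functions of \cite[Proposition~7.1]{GT10} and \cite[Lemma~3.5]{FHK13}.

\begin{lemma}\label{L:GvN}
There is $c=c(d,k)>0$ such that, for every $(d,k,L)$-system at scale $N$ and all $F_i$ with $\norm{F_i}_{L^{2k}[N]}\le1$,
$$
\frac1{N^d}\Big|\sum_{n\in\Omega}\prod_{i=1}^kF_i(\psi_i(n))\Big|\ll_L\Big(\min_i\norm{F_i}_{U^{k+1}[N]}+\frac1N\Big)^c .
$$
\end{lemma}

\begin{proof}
Suppose that the minimum occurs at $i=1$. Set $F_i=0$ outside $[N]$, and let $1\le H\le N$. Each $\psi_i$ is $O(N^{d-1})$-to-one on $[-2N,2N]^d\cap\Z^d$. By H\"older's inequality, at a cost $O(H^{-1/2})$ we may replace $\one_\Omega$ by the average of its translates by $[N/H]^d$, and delete the values of $F_2,\dots,F_k$ of modulus larger than $H$. Pass to $\Z_M^d$, where $M\asymp N$ is a sufficiently large prime. By Parseval's identity, the Fourier coefficients of the smoothed cutoff have $\ell^1$-norm $O(H^{d/2})$.

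Replace the cutoff by a single character. Choose $v_0,\dots,v_k\in\Z_M^d$ on which the linear part of $\psi_1$ equals $1$, and such that the linear part of $\psi_i$ vanishes at $v_i$ for $i\ge2$. Substitute $n+\sum h_iv_i$ for $n$ and apply \eqref{E:box}. Altogether we get the bound $O(H^{-1/2}+H^{d/2+k}\norm{F_1}_{U^{k+1}[N]})$, and we optimize $H$.
\end{proof}

\begin{lemma}\label{L:PET}
For $V_n$ as in \eqref{E:V} there is $s\in\N$ such that $\|\E_{n\in[N]}w(n)V_n\|_{L^2(\mu)}\ll\norm w_{U^s[N]}$ for all $N$ and all $w\colon[N]\to\C$.
\end{lemma}

\begin{proof}
For a family $\mathcal F=(p_1,\dots,p_m)$ of polynomial maps $\Z\to\Z^\ell$, let $\norm w_{\mathcal F}$ be the supremum of $\|\sum_nw(n)\prod_jT^{p_j(n)}F_j\|_2$ over all $F_j$ bounded by $1$. Constant members can be dropped, and the empty family gives $|\sum w(n)|$. Otherwise let $p_1$ have least degree. Expanding the square and using the invariance of $\mu$ under $T^{-p_1(n)}$ gives
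$$
\norm w_{\mathcal F}^2\le\sum_{h\in\Z}\norm{\Delta_hw}_{\mathcal F_h},\qquad \mathcal F_h:=\big(p_j-p_1,\ p_j(\cdot+h)-p_1\big)_j .
$$
For every $h$, the new family has the same leading coefficients in degrees above $\deg p_1$, and fewer distinct leading coefficients in degree $\deg p_1$. Its size is at most $2m$. Lexicographic induction on these counts shows that the process ends after a number of steps bounded in terms of $m$ and the degrees. We conclude by using $\sum_h\norm{\Delta_hw}_{U^s[N]}\ll N\norm w_{U^{s+1}[N]}^2$ at each step.
\end{proof}

\subsection{Tools from number theory}
We have $c_q(n)=\sum_{j\mid(n,q)}j\mob(q/j)$. Hence $\sum_{j\mid q}c_j(n)=q\one_{q\mid n}$, and $|c_q|$ has mean at most $\sum_{j\mid q}\mob(j)^2\le\tau(q)$. For the forms of a $(d,k,L)$-system, let $\fs(\vec q)$ be the mean value of $\prod_ic_{q_i}(\psi_i(n))$ over $n\in\Z^d$. It is multiplicative in $\vec q\in\N^k$.

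\begin{lemma}\label{L:singular}
The series $\sum_{\vec q}|\fs(\vec q)|\prod_iq_i^{-1+1/(4k)}$ has Euler factors $1+O_{d,k,L}(p^{-7/4})$.
\end{lemma}

\begin{proof}
By adding a new variable and a form with modulus $1$, we may assume that $k\ge2$. Let $q_i=p^{j_i}$, with $j_1\ge j_2\ge\cdots$ and $j_1\ge1$. Let $p^v\le L$ be the largest power of $p$ dividing the linear part of $\psi_1$. If $j_2<j_1-v$, translations by $p^{j_1-v-1}\Z^d$ fix the factors with $i\ge2$ and average the first to zero. Otherwise, since $(\psi_1,\psi_2)$ has bounded density on $\mathcal O_p^2$, we get $|\fs(\vec q)|\ll q_3\cdots q_k\ll p^{-2j_1}\prod_i q_i$. The Euler factor is thus $1+O(\sum_{j\ge1}(j+1)^kp^{-7j/4})$.
\end{proof}

We write $\sum_\chi^{R}$ for a sum over the primitive characters of conductor at most $R$, including the trivial one. The large sieve of P.~Gallagher~\cite{Ga70} states that, for $T\ge1$,
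\begin{equation}\label{E:sieve}
\sum\nolimits_\chi^R\int_{-T}^T\Big|\sum_na_n\chi(n)n^{-it}\Big|^2dt\ll\sum_n(n+R^2T)|a_n|^2 .
\end{equation}

Two standard devices produce bilinear sums. First, list the prime factors of a $y$-smooth integer $n>A\ge1$ in increasing order, and stop when their product exceeds $A$. This gives a unique factorization
\begin{equation}\label{E:factor}
n=ab,\qquad a/P^+(a)\le A<a,\qquad P^+(a)\le P^-(b),
\end{equation}
and here $a\le Ay$. Second, for integers $0\le u,v\le M$ we have
$$
\one_{u\le v}=\int_0^1\e(\theta(v-u))\sum_{j=0}^M\e(-j\theta)\,d\theta .
$$
So a condition such as $P^+(a)\le P^-(b)$ or $b\le\lfloor X/a\rfloor$ can be removed from a bilinear sum by multiplying the coefficients by phases, at the cost of a logarithm. We call this \emph{separation of variables}.

Finally we collect known facts on smooth numbers.

\begin{lemma}\label{L:smooth}
Let $N\to\infty$, $(\log N)^2\le y\le N^{1/4}$ and $\alpha=\alpha(N,y)$. Fix $A\ge1$, put $z=(\log N)^A$, and let $N/z^2\le x\le3N$.
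\begin{enumerate}[(i)]
\item $\alpha<1$, $y^{1-\alpha}\ll\log N$, and $N^\alpha\prod_{p\le y}(1-p^{-\alpha})^{-1}\ll\Psi(N,y)\log N$.
\item $\Psi(N/v,y)\ll v^{-\alpha}\Psi(N,y)$ for all $v\ge1$.
\item $\Psi(x+x/z,y)-\Psi(x,y)=(\alpha+o(1))\Psi(x,y)/z$.
\item If $y\ge(\log N)^{\kappa}$ with $\kappa=\kappa(A)$ large enough, then $\sum_{n\in S(x,y)}\chi(n)\ll\Psi(x,y)/z$ for every non-principal character $\chi$ of modulus at most $z$.
\end{enumerate}
\end{lemma}

For (i) see \cite[Theorems~1 and~2]{HT86}, and for (ii) see \cite[Th\'eor\`eme~2.4]{BT05}. Part (iii) follows from \cite[Theorem~4]{HT86} when $\log N/\log y\ge(\log\log N)^2$, and from \cite[Theorems~1 and~3]{Hi86} otherwise. Part (iv) is a weak consequence of \cite[Theorem~1]{Ha12}; see also~\cite{Dr15}.

\subsection{Bilinear sums of multiple correlation sequences}

\begin{definition}
Let $\CC_\ell(\Z^d)$ consist of the sequences $G(v)=\int\prod_{i=1}^\ell T_i^vF_i\,d\mu$, where $T_1,\dots,T_\ell$ are commuting probability preserving actions of $\Z^d$ and $|F_i|\le1$. We write $\CC_\ell:=\CC_\ell(\Z)$. For finitely supported $W$ on $\Z^d$ let
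$$
\norm W_{(\ell)}:=\sup_{G\in\CC_\ell(\Z^d)}\Big|\sum_vW(v)G(v)\Big| .
$$
\end{definition}

These classes increase with $\ell$. For fixed $\ell$ they are closed under conjugation, affine substitutions, products (use product systems) and convex combinations (use disjoint unions). For $\ell\ge2$ they contain the additive characters, and hence the indicators of residue classes. If $F\colon\Z_M\to\C$ is bounded by $1$, its \emph{dual function}
\begin{equation}\label{E:dual}
n\mapsto\E_{h\in\Z_M^\ell}\prod_{\omega\in\{0,1\}^\ell\setminus\{0\}}\mathsf C^{|\omega|}F(n+\omega\cdot h)
\end{equation}
belongs to $\CC_\ell$. To see this, let $T_i$ shift the coordinate $h_i$, and group the factors according to the first non-zero coordinate of $\omega$.

Clearly $\norm W_{(1)}=|\sum W|$. Composing with $T_\ell^{-v}$ and removing $F_\ell$ by the Cauchy--Schwarz inequality gives
\begin{equation}\label{E:vdC}
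\norm W_{(\ell)}^2\le\sum_{h\in\Z^d}\norm{\Delta_hW}_{(\ell-1)} .
\end{equation}
It follows that $\norm W_{(\ell)}\ll N\norm W_{U^\ell[N]}$ for $W$ supported on $[N]$. This is the anti-uniformity property used in~\cite{F15}. In the rest of this subsection $\ell\ge2$ is fixed, and constants may depend on it.

\begin{proposition}\label{P:bilinear}
Let $A,B\in\N$, $D\in\CC_\ell$, $|g_1|\le1$ and $\norm{g_2}_{L^2[B]}\le1$. Then
$$
\big|\E_{a\in[A],\,b\in[B]}\,g_1(a)g_2(b)D(ab)\big|\ll\norm D_{\AP[AB]}^c+\min(A,B)^{-c}.
$$
\end{proposition}

This plays the role of the Type~II estimate for nilsequences of B.~Green and T.~Tao~\cite{GT12}. The proof uses the degree lowering method of S.~Peluse and S.~Prendiville~\cite{Pe19,PP24}. Its arithmetic input is the next lemma. By a \emph{frequency} of a periodic sequence we mean a rational at which its Fourier coefficient is not zero.

\begin{lemma}\label{L:CRT}
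There is $C$ with the following property. Let $0<\delta\le1/2$, $A\ge\delta^{-C}$, $N\ge A^{2^\ell}$ and $\theta\in\R$. For $a\in[A]$ let $I_a\subset[N]$ be an interval, and let $w_a$ be an $a$-periodic sequence such that $|w_a|$ has mean at most $1$. Suppose that
$$
W(a,x):=\one_{[A]}(a)\one_{I_a}(x)\,w_a(x)\,\e(\theta x/a)
$$
satisfies $\norm W_{(\ell)}\ge\delta AN$. Then there are $a_\omega\in[A]$ and frequencies $\xi_\omega$ of $w_{a_\omega}$, indexed by $\omega\in\{0,1\}^{\ell-1}$, such that $(a_\omega,a_{\omega'})\le\delta^{-C}$ for $\omega\ne\omega'$, and
$$
\sum_\omega\frac{(-1)^{|\omega|}}{a_\omega}\ne0,\qquad
\Big\|\sum_\omega(-1)^{|\omega|}\Big(\xi_\omega+\frac\theta{a_\omega}\Big)\Big\|\le\frac{A^C}N .
$$
\end{lemma}

\begin{proof}
For $j=0,\dots,\ell-1$ we construct shifts $h_i=(u_i,z_i)\in\Z^2$, $i\le j$, with $u_i\ne0$, and a set $\CA_j\subset[A]$, with two properties. For $a\in\CA_j$ the numbers $a+\omega\cdot u$, $\omega\in\{0,1\}^j$, lie in $[A]$ and have pairwise greatest common divisors $\lesssim1$. And
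$$
W_j(a,x):=\one_{\CA_j}(a)\,\Delta_{h_1}\cdots\Delta_{h_j}W(a,x)\quad\text{satisfies}\quad\norm{W_j}_{(\ell-j)}\gtrsim AN .
$$
Start with $\CA_0=[A]$. A product of non-negative sequences with periods $n_i$ and means at most $1$ has mean at most $\prod n_i/\operatorname{lcm}(n_i)\le\prod_{i<i'}(n_i,n_{i'})$. Since $N\ge A^{2^\ell}$, the first property therefore implies
\begin{equation}\label{E:L1}
\sum_x|W_j(a,x)|\lesssim N\quad\text{for every }a .
\end{equation}

Suppose that step $j<\ell-1$ is complete. By \eqref{E:vdC},
$$
\sum_{u',z'}\norm{\Delta_{(u',z')}W_j}_{(\ell-j-1)}\gtrsim A^2N^2 .
$$
Call a pair $a,a'\in\CA_j$ bad if $a=a'$, or if some $a+\omega\cdot u$ and $a'+\omega'\cdot u$ have a common divisor larger than $H$. There are $O(A+A^2/H)$ bad pairs. Delete from $\Delta_{(u',z')}W_j$ the values at those $(a,x)$ for which $a,a+u'$ is bad. By \eqref{E:L1}, the total mass deleted, summed over all $u',z'$, is $\lesssim(A+A^2/H)N^2$. For a suitable $H\lesssim1$, and $C$ large, this is less than half of the lower bound above. Only $O(AN)$ shifts contribute, so one of them can serve as $h_{j+1}$. We take for $\CA_{j+1}$ the set of $a$ such that $a,a+u_{j+1}$ lie in $\CA_j$ and are not a bad pair.

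At the end, $|\sum_{a,x}W_{\ell-1}(a,x)|\gtrsim AN$. The rational function $\sum_\omega(-1)^{|\omega|}/(a+\omega\cdot u)$ of $a$ is asymptotic to $(\ell-1)!\,u_1\cdots u_{\ell-1}a^{-\ell}$, so it has at most $2^\ell$ zeros. By \eqref{E:L1} there is $a\in\CA_{\ell-1}$, not a zero, with $|\sum_xW_{\ell-1}(a,x)|\gtrsim N$. Put $a_\omega=a+\omega\cdot u$ and expand each $w_{a_\omega}$ in a Fourier series. We obtain at most $A^{2^\ell}$ geometric sums with coefficients bounded by $1$. One of them is $\gtrsim NA^{-2^\ell}$, which gives the last assertion.
\end{proof}

We deduce that a correlation sequence has nearly the same averages on the multiples of a typical integer $t$ as on all integers. Put
$$
\CE_N(D,t):=\max_{I\subset[N]\text{ an interval}}\frac1N\Big|\sum_{n\in I}(t\one_{t\mid n}-1)D(n)\Big| .
$$

\begin{lemma}\label{L:sample}
There are $c_1,c_2\in(0,1/2)$ such that the following holds when $X\ge Y$ and $Y$ is large.
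\begin{enumerate}[(i)]
\item If $p$ is a uniformly chosen prime in $(X^{c_1}/2,X^{c_1}]$, then $\E_p\,\CE_N(D,p)\ll X^{-c_2}$ for all $D\in\CC_\ell$ and $N\ge X$.
\item There is a random integer $t$, with $Y\le X/t\le Y^2$ and with all prime factors larger than $Y^{c_1}$, such that $\E_t\,\CE_N(D,t)\ll Y^{-c_2}$ for all $D\in\CC_\ell$ and $N\ge X$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $A=X^{c_1}$, and suppose that the average exceeds $X^{-c_2}$. Take $w_p(x)=\frac12\lambda_p(p\one_{p\mid x}-1)$ for the primes in question, with suitable $|\lambda_p|=1$, and $w_a=0$ for other $a$. If $c_1$ is small and $c_2$ is much smaller, Lemma~\ref{L:CRT} applies with $\theta=0$ and $\delta=X^{-2c_2}$. The $a_\omega$ are then distinct primes and the $\xi_\omega$ are not integers. Hence $A^{-2^\ell}\le A^C/N$, which is false.

(ii) Put $X_0=X$. As long as $X_i>Y^2$, choose a prime $p_i$ as in (i) for the parameter $X_i$, and set $X_{i+1}=X_i/p_i$. Let $t$ be the product of the chosen primes. We have
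$$
\CE_N(D,t'p)\le\CE_N(D,t')+\CE_{N/t'}(D(t'\,\cdot),p),
$$
and $D(t'\,\cdot)\in\CC_\ell$. So the expected error is $\ll\E\sum_iX_i^{-c_2}\ll Y^{-c_2}$.
\end{proof}

\begin{lemma}\label{L:major}
There is $C$ with the following property. Let $0<\delta\le1/2$, let $A\ge\delta^{-C}$ and $B$ be positive integers, $G\in\CC_\ell(\Z^2)$, and $I\subset[B]$ an interval. If
$$
\E_{a\in[A]}\Big|\frac1B\sum_{b\in I}G(a,ab)\,\e(\theta b)\Big|\ge\delta,
$$
then $\norm{q\theta}\le\delta^{-C}/B$ for some positive integer $q\le\delta^{-C}$.
\end{lemma}

\begin{proof}
Let $H(a)$ be the square of the quantity being averaged. The map $a\mapsto(a,ab)$ is linear for fixed $b$, so $H\in\CC_\ell$. Apply Lemma~\ref{L:sample}(ii) to $H$, with $X=N=A$ and $Y$ a large fixed power of $1/\delta$. We get $t$ such that $A':=A/t\in[Y,Y^2]$ and $\sum_{a\le A'}H(ta)\ge\delta^2A'/2$. Discarding $a\le\delta^2A'/4$, we find
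$$
\sum_{a\le A'}a\Big|\sum_{b\in I}G(ta,tab)\,\e(\theta b)\Big|\ge\frac{\delta^4}{16}A'^2B .
$$
We may assume that $B\ge A'^{2^\ell}$, for otherwise $q=1$ works. The sequence $G(ta,tx)$ lies in $\CC_\ell(\Z^2)$. So Lemma~\ref{L:CRT} applies on $[A']\times[A'B]$ with $w_a(x)=\lambda_aa\one_{a\mid x}$, where $|\lambda_a|=1$. Multiply its conclusion by $\prod a_\omega$. The positive integer $q=|\sum(-1)^{|\omega|}/a_\omega|\prod a_\omega$ satisfies $q\lesssim1$ and $\norm{q\theta}\lesssim1/B$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:bilinear}]
Suppose that the left side is at least $\delta\in(0,1/2]$, and that $A,B$ exceed a sufficiently large power of $1/\delta$. We must show that $\norm D_{\AP[AB]}\gtrsim1$.

\emph{Step 1: lowering the degree.} On $\Z_{2B}$ define $F_a(b):=g_1(a)D(ab)\one_{[B]}(b)$ and $F:=\E_aF_a$. Then $\norm F_{L^2[B]}\ge\delta$. On $[B]$ the function $F$ agrees with an element of $\CC_\ell$, so \eqref{E:vdC} gives $\norm F_{U^\ell}\gtrsim1$. We claim that, for $1\le r\le\ell-2$,
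\begin{equation}\label{E:lower}
\norm F_{U^{r+2}}\gtrsim1\quad\Longrightarrow\quad\norm F_{U^{r+1}}\gtrsim1 .
\end{equation}
The hypothesis gives a set $\CH\subset\Z_{2B}^r$ of density $\gtrsim1$ and a map $\xi\colon\Z_{2B}^r\to\Z_{2B}$ with $|\widehat{\Delta_hF}(\xi(h))|\gtrsim1$ on $\CH$. For suitable $\lambda$ with $|\lambda|=\one_\CH$ we then have
$$
\E_{h,b}\,\lambda(h)\,\Delta_hF(b)\,\e(-b\xi(h)/2B)\gtrsim1 .
$$
Expand the factor $F(b+h_1+\dots+h_r)$ as an average over $a$. Every other factor of $\Delta_hF(b)$ omits some $h_i$. Applying \eqref{E:box} for fixed $a,b$, and then averaging, we get
$$
\E_{h^0,h^1}\one_\CH(h^1)\,\E_a\big|\widehat{\Delta_{h^1-h^0}F_a}(\partial\xi)\big|\gtrsim1,\qquad
\partial\xi:=\sum_\omega(-1)^{r-|\omega|}\xi(h^\omega).
$$
Represent the coordinates of $h=h^1-h^0$ in $(-B,B]$. Then $\Delta_hF_a(b)=|g_1(a)|^{2^r}\one_I(b)G(a,ab)$, where $I\subset[B]$ is an interval and
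$$
G(a,x)=\prod_\omega\mathsf C^{r-|\omega|}D(x+a\,\omega\cdot h)\in\CC_\ell(\Z^2).
$$
By Lemma~\ref{L:major}, for a proportion $\gtrsim1$ of the pairs $(h^0,h^1)$ we have $h^1\in\CH$, and $\partial\xi$ lies in a fixed set of size $\lesssim1$. Fix $h^0$ and the value of $\partial\xi$ by the pigeonhole principle. On a subset of $\CH$ of density $\gtrsim1$ we then have $\xi=\xi_1+\dots+\xi_r$, where $\xi_i$ does not depend on the $i$-th coordinate. Using \eqref{E:box} once more,
\begin{align*}
1&\lesssim\E_h\Big|\widehat{\Delta_hF}\Big(\sum_i\xi_i(h)\Big)\Big|^2
=\E_{b,m,h}\,\Delta_h\Delta_mF(b)\prod_i\e(-m\xi_i(h)/2B)\\
&\le\E_m\norm{\Delta_mF}_{U^r}\le\norm F_{U^{r+1}}^2 .
\end{align*}
This proves \eqref{E:lower}.

Thus $\norm F_{U^2}\gtrsim1$, and $\E_a|\E_{b\in[B]}D(ab)\e(\theta b)|\gtrsim1$ for some $\theta$. By Lemma~\ref{L:major} we can split $[B]$ into $\lesssim1$ progressions on which $\e(\theta b)$ is nearly constant. We obtain $\eta$ with $1\lesssim\eta\le1/2$, and a progression $P\subset[B]$ in a class $r\bmod q$, of difference $q\le1/\eta$, such that
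$$
H(a):=\Big|\frac1B\sum_{b\in P}D(ab)\Big|^2\quad\text{satisfies}\quad\E_{a\in[A]}H(a)\ge\eta .
$$

\emph{Step 2: finding a progression for $D$.} Let $R=\eta^{-C_1}$ and $Y=\eta^{-C_2}$, where $C_1$ is large and $C_2$ is much larger. Below, the exponents $O(1)$ do not depend on $C_1,C_2$. By Lemma~\ref{L:sample}(ii) there is $t$, free of primes up to $R$, such that $A':=A/t\in[Y,Y^2]$ and
\begin{equation}\label{E:goodt}
\CE_A(H,t)+\sum_{j\le R}\sum_{v\bmod j}\CE_{AB}(D\one_{v\bmod j},t)\ll R^2Y^{-c_2}.
\end{equation}
Put $D'=D(t\,\cdot)$ and $N'=A'B$. We have $H(ta)\ge\eta/4$ for at least $\eta A'/4$ values $a\le A'$. Also, the mean of $\sum_{j\mid aq,\,j\le R}\tau(j)$ over $a\le A'$ is $O(q\log^2R)$. So we can keep a set $\CA$ of at least $\eta A'/8$ of these values, on which $a\ge\eta A'/16$ and this divisor sum is at most $M=O(\eta^{-2}\log^2R)$.

For $a\in\CA$ let $I_{aq}$ be the smallest interval containing $aP$, and put
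$$
w_{aq}(x):=\lambda_a\,aq\,\one_{x\equiv ar\bmod aq}=\lambda_a\sum_{j\mid aq}c_j(x-ar).
$$
With a suitable choice of $|\lambda_a|=1$,
\begin{equation}\label{E:typeI}
\sum_{a\in\CA}\sum_{x\in I_{aq}}w_{aq}(x)D'(x)\ge\eta^{O(1)}A'N' .
\end{equation}

Suppose that the terms with $j>R$ contribute at least half of this. Their sum has mean modulus at most $M+1$. After dividing by $M+1$, we can apply Lemma~\ref{L:CRT} on $[qA']\times[N']$ with $\theta=0$. We get frequencies $\xi_\omega$ with denominators larger than $R$. Since $B$ exceeds a large power of $qA'$, their alternating sum is an integer. The denominator of $\xi_0$ then divides $(a_0,\prod_{\omega\ne0}a_\omega)$, which is at most $(\eta^{-1}\log R)^{O(1)}$. For large $C_1$ this is less than $R$, a contradiction.

So the terms with $j\le R$ contribute at least half of \eqref{E:typeI}. Hence there is a progression in $[N']$, of difference at most $R$, over which the sum of $D'$ has modulus at least $\eta^{O(1)}R^{-3}N'$. As $t$ is coprime to the difference, \eqref{E:goodt} gives
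$$
\norm D_{\AP[AB]}\ge\eta^{O(1)}R^{-3}-O(R^2Y^{-c_2})\gtrsim1 .\qedhere
$$
\end{proof}

\section{Proof of main results}

\subsection{Proof of Theorem~\ref{T:structure}}
Fix $s\ge2$ and $c_0>0$. Given also $\gamma$, call $F\colon[N]\to\C$ \emph{$M$-admissible} if $\norm F_{L^\gamma[N]}\le M$ and
$$
|\E_{n\in[N]}F(n)D(n)|\le M\big(\norm D_{\AP[2N]}+1/N\big)^{c_0}\quad\text{for all }D\in\CC_s .
$$
The least such $M$ is a norm of $F$.

\begin{lemma}\label{L:admissible}
If $\gamma$ is large in terms of $s,c_0$, then every $M$-admissible $F$ satisfies
$$
\norm F_{U^s[N]}\ll M\big(\norm F_{\AP[N]}/M+1/N\big)^c .
$$
\end{lemma}

\begin{proof}
Take $M=1$ and $\delta=\min(\norm F_{U^s[N]},1/2)$. We may assume that $\delta>0$ and that $N$ exceeds a large power of $1/\delta$. Define $F':=\delta F\one_{|F|\le1/\delta}$, and extend it by zero to $\Z_{2N}$. Then $|F'|\le1$ and $\norm{\delta F-F'}_{L^{2^s}[N]}\le\delta^{\gamma/2^s}$. The exponents below do not depend on $\gamma$, so for large $\gamma$ we may pass freely between $\delta F$ and $F'$. In particular $\norm{F'}_{U^s}\gtrsim1$.

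Suppose that $\norm{F'}_{U^j}\gtrsim1$, where $3\le j\le s$. Then $F$ has correlation $\gtrsim1$ with the dual function $D\in\CC_j$ of $F'$, so $\norm D_{\AP[2N]}\gtrsim1$. The indicator of a progression is an average of modulated intervals, and so its Fourier transform on $\Z_{2N}$ is bounded in $\ell^{4/3}$. Hence $\|\widehat D\|_{\ell^4}\gtrsim1$, and $|\widehat D(\xi)|\gtrsim1$ for some $\xi$.

In the expression for $\widehat D(\xi)$ given by \eqref{E:dual}, fix $h_j$. What remains is a Gowers inner product of order $j-1\ge2$. Its entries are bounded by $1$, and one of them is a modulated translate of $\overline{F'}$. Therefore $\norm{F'}_{U^{j-1}}\gtrsim1$.

By induction $\norm{F'}_{U^2}\gtrsim1$, so $F$ has correlation $\gtrsim1$ with some $\e(\theta n)$. Admissibility gives $\norm{\e(\theta\,\cdot)}_{\AP[2N]}\gtrsim1$, and so $\norm{q\theta}\lesssim1/N$ for some $q\lesssim1$. Splitting $[N]$ into $\lesssim1$ progressions on which $\e(\theta n)$ is nearly constant, we get $\norm F_{\AP[N]}\gtrsim1$.
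\end{proof}

Next we expand $f_R$ in multiplicative characters. Let $\chi$ be primitive of conductor $q$, with Gauss sum $\fg(\chi)$ of modulus $\sqrt q$. Detecting the condition $(a,r)=1$ by M\"obius inversion gives
\begin{equation}\label{E:gauss}
c_{\chi,r}(n):=\sum_{\substack{a\bmod qr\\(a,r)=1}}\chi(a)\,\e\Big(\frac{an}{qr}\Big)
=\fg(\chi)\sum_{j\mid(n,r)}j\,\overline\chi(n/j)\,(\mob\chi)(r/j).
\end{equation}
By orthogonality, $\phi(q')c_{q'}(n-m)$ is the sum of $c_{\chi,r}(n)\overline{c_{\chi,r}(m)}$ over all $\chi,r$ with $qr=q'$. Insert this in \eqref{E:fR}. Since $f$ is completely multiplicative, we obtain
\begin{equation}\label{E:characters}
f_R(n)=\sum\nolimits_\chi^R\sum_{r\le R/q}\frac{\overline{\fg(\chi)}\,c_{\chi,r}(n)}{\phi(qr)}\sum_{j\mid r}f(j)\,(\mob\overline\chi)(r/j)\,\fm_\chi(n/j),
\end{equation}
where $\fm_\chi(x):=\sum_mf(m)\chi(m)m^{-1}K_R(\log(x/m))$.

Put $\ve=1-\sigma$ and $z=-\ve+it$. Fourier inversion gives
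\begin{equation}\label{E:mellin}
\fm_\chi(x)=\int_\R\widetilde K(t)\,\CH(\chi,t)\,x^z\,dt,\qquad \CH(\chi,t):=\sum_m\frac{f(m)\chi(m)}{m^{\sigma+it}} .
\end{equation}
Here $\widetilde K(t):=\frac1{2\pi}\int K_R(v)\exp(-zv)\,dv\ll\min(1,R^2/t^2)$, and $m$ may be restricted to any interval containing $[x/2,2x]$. Always $|\CH|\le Z$. Thus
\begin{equation}\label{E:expansion}
f_R(n)=\sum\nolimits_\chi^R\int_\R\widetilde K(t)\,\CH(\chi,t)\,g_{\chi,t}(n)\,dt,
\end{equation}
where
\begin{equation}\label{E:g}
g_{\chi,t}(n):=n^z\sum_{r\le R/q}\frac{\overline{\fg(\chi)}\,c_{\chi,r}(n)}{\phi(qr)}\sum_{j\mid r}f(j)j^{-z}(\mob\overline\chi)(r/j).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{T:structure}]
We may assume that $s\ge k+1$. We choose in turn $c_0$ small, $\gamma\ge2k$ large enough for Lemma~\ref{L:admissible}, and $\eta$ small. Finally $\ve=1-\sigma$ is required to be small in terms of all of these. In the first four steps $R$ is any number in $[2,N^\eta]$. Note that $\CD\ge N^{-\ve}$.

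\emph{Step 1: the expansion has small total mass.} Restrict $\CH$ to $N^{1/2}<m\le2N$. Then \eqref{E:expansion} holds for $N^{3/4}<n\le N$. We claim that
\begin{equation}\label{E:mass}
\sum\nolimits_\chi^R\int_\R|\widetilde K(t)\CH(\chi,t)|\,dt\ll Z\,(R^6y)^{2\ve}\log^4N .
\end{equation}
The range $|t|>T$ contributes $O(ZR^4/T)$, so it suffices to treat $|t|\le R^4$. Use \eqref{E:factor} twice, with $A=R^6$, to write $m=abm'$ with $A<a,b\le Ay$. Fix $m'$. Three inequalities link $a$ and $b$, and separation of variables removes them at a cost $O(\log^3N)$. We are left with products of two Dirichlet polynomials supported on $(A,Ay]$, whose $n$-th coefficients are at most $(Ay)^\ve/n$. By the Cauchy--Schwarz inequality and \eqref{E:sieve}, such a product contributes $O((Ay)^{2\ve}\log N)$. Summing over $m'$ with the weight $|f(m')|m'^{-\sigma}$ proves \eqref{E:mass}.

\emph{Step 2: $f_R$ is admissible.} Let $g=g_{\chi,t}$. From \eqref{E:gauss} and \eqref{E:g},
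$$
|g(n)|\ll n^{-\ve}R^\ve\log N\sum_{j\mid n}j\sum_{r\le R,\ j\mid r}\frac{\tau(r)}r\ll n^{-\ve}R^\ve\tau(n)^2\log^3N .
$$
Hence $\norm g_{L^\gamma[B]}\ll B^{-\ve}R^\ve\log^CN$ for $B\le N$. Moreover,
$$
g(pb)=\overline\chi(p)\,p^z\,g(b)\quad\text{for every prime }p>R .
$$
We exploit this relation in the manner of Da\-bous\-si and K\'atai~\cite{K86}.

Let $D\in\CC_s$, and take $c_1,c_2$ from Lemma~\ref{L:sample}. The sequence $g(n)n^{-z}$ is a combination of additive characters with coefficients of total modulus $O(R^3)$. Lemma~\ref{L:sample}(i) and partial summation give
$$
\E_{n\in[N]}g(n)D(n)=\E_p\,\frac pN\sum_{b\le N/p}\overline\chi(p)p^z\,g(b)\,D(pb)+O\big(R^3(1+|t|)N^{-c_2}\log N\big),
$$
where $p$ runs over the primes in $(N^{c_1}/2,N^{c_1}]$. Separate the variables and apply Proposition~\ref{P:bilinear}. For $|t|\le N^{c_2/2}$ we find that $g$ is $O(N^{-\ve}R^\ve\log^CN)$-admissible, with a value of $c_0$ that depends only on $s$.

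The larger $t$ have total mass $O(ZR^4N^{-c_2/2})$ in \eqref{E:mass}, so for them the bound on $\norm g_{L^\gamma[N]}$ suffices. On $n\le N^{3/4}$ we use the trivial bound $f_R(n)\ll R^3$, and we estimate the right side of \eqref{E:expansion} by its $L^2$-norm. We conclude that $f_R$ is $M_R$-admissible, where
$$
M_R:=C\,\CD\,\CL^CR^{13\ve}.
$$
This proves (i).

\emph{Step 3: $f$ is admissible.} Discard $n\le N^{1/4}$, and use \eqref{E:factor} with threshold $N^{1/4}$, so that $N^{1/4}<a\le N^{1/2}$. Split $a$ into dyadic ranges $(A/2,A]$, with $b\le2N/A$. After separation of variables, Proposition~\ref{P:bilinear} shows that $f$ is $O(\log^3N)$-admissible. In particular it is $N^\ve M_R$-admissible.

\emph{Step 4: sums over progressions.} We claim that, for $q_0\le R$ and $x\le N$,
\begin{equation}\label{E:AP}
\sum_{n\le x,\ n\equiv v\bmod q_0}(f_R(n)-f(n))\ll M_RN/R .
\end{equation}
The periodic sequence $\one_{n\equiv v\bmod q_0}\,c_q(n-m)$ has mean $\one_{q\mid q_0}c_q(v-m)/q_0$, and these means add up to $\one_{m\equiv v\bmod q_0}$. The kernel has total variation $O(R)$. By partial summation, the sum of $f_R$ in \eqref{E:AP} is
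$$
\sum_{m\equiv v\bmod q_0}f(m)\int_0^{x/m}K_R(\log w)\,dw+O(R^5\log N).
$$
The integral is $1+O(1/R)$ if $\log(x/m)>1/R$, it vanishes if $\log(x/m)<-1/R$, and it is always bounded. Also $\sum_{m\le N}|f(m)|\le\CD N$.

It remains to bound the sum of $|f(m)|$ over $|\log(x/m)|\le1/R$, and we may assume that $x\ge2R$. Write $m=ab$ with $R<a\le Ry$, by \eqref{E:factor}. A value of $b$ that occurs satisfies $R\ll x/b\ll Ry$, and it comes with
$$
O\big(x/(Rb)\big)=O\big(R^{-1}(Ry)^\ve(x/b)^\sigma\big)
$$
values of $a$. The sum is therefore $O(\CD(Ry)^\ve N/R)$, and \eqref{E:AP} follows.

\emph{Step 5: the descent.} Let $R$ be as in the statement, let $R_j=2^jR$, and choose $J$ with $N^\eta/2<R_J\le N^\eta$. Put $F_j=f_{R_j}$ for $0\le j\le J$, and $F_{J+1}=f$. Since $N^\ve\ll R_J^{\ve/\eta}$, Steps 2 and 3 show that $F_j$ and $F_{j+1}$ are both $M_j$-admissible, with
$$
M_j:=C\,\CD\,\CL^CR_j^{C\ve},
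$$
where $C$ does not depend on $\ve$. We have $\norm{F_{j+1}-F_j}_{\AP[N]}\ll M_jR_j^{-1/2}$. For progressions of difference at most $R_j$ this follows from \eqref{E:AP}, and for the others from the Cauchy--Schwarz inequality. Lemma~\ref{L:admissible} now gives
$$
\norm{F_{j+1}-F_j}_{U^s[N]}\ll M_jR_j^{-c}.
$$
For small $\ve$ we can sum over $j$, and we get (ii).

Multiplication by $\one_{\mathcal R}$ is an average of modulations, so it does not increase the $U^s[N]$-norm. Replace $F_{j+1}$ by $F_j$ in the count in (iii), one factor at a time. By Lemma~\ref{L:GvN}, the count changes by $O(N^dM_j^kR_j^{-c})$. Summing over $j$ gives (iii).
\end{proof}

\subsection{Proof of Theorem~C}
Let $f$ be the indicator of the $y$-smooth numbers, $\sigma=\alpha$, and $\rho=\Psi(N,y)/N$. By Lemma~\ref{L:smooth}(i) we have $1-\alpha\le2/\kappa$ for large $N$, and also $\CD\ll\rho\log N$ and $\CL\ll\log^2N$. Take $R=(\log N)^A$, with $A$ large in terms of $d,k$, and then take $\kappa$ large in terms of $A$.

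By Theorem~\ref{T:structure}(iii), replacing $f$ by $f_R$ changes the count by $o(\rho^kN^d)$. By part (i) and H\"older's inequality, the same is true if we then replace $\Omega$ by the convex set
$$
\Omega':=\Omega\cap\{\min\nolimits_i\psi_i\ge N/R\}.
$$
In \eqref{E:characters} we now need $\fm_\chi(x)$ only for $N/R^2\le x\le N$. There $\fm_\chi(x)\ll R^{O(1)}\rho$. For non-trivial $\chi$, Lemma~\ref{L:smooth}(iv) and partial summation save any fixed power of $R$, provided that $\kappa$ is large enough. So we may keep only the trivial character, whose contribution to $f_R(n)$ is
$$
\sum_{q\le R}a_q(n)c_q(n),\qquad a_q(x):=\frac1{\phi(q)}\sum_{j\mid q}\mob(q/j)\,\fm_1(x/j).
$$
Here we used that $f(j)=1$ for $j\le R\le y$. On $[N/R,N]$ the functions $a_q$ are bounded by $R^{O(1)}$ and have Lipschitz constant $R^{O(1)}/N$. Cutting $\Omega'$ into cubes of side $q_1\cdots q_k$, we find that the count equals
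\begin{equation}\label{E:main}
\sum_{q_1,\dots,q_k\le R}\fs(\vec q)\int_{\Omega'}\prod_{i=1}^ka_{q_i}(\psi_i(x))\,dx+o(\rho^kN^d).
\end{equation}

Lemma~\ref{L:smooth}(iii), with $z=R^2$, shows that $\fm_1(x)=(\alpha+o(1))\Psi(x,y)/x$ in our range. By iteration it also gives $\Psi(x,y)\sim(x/N)^\alpha\Psi(N,y)$ for $x\asymp N$. Together with part (ii) of that lemma, this yields the uniform bound
\begin{equation}\label{E:dominate}
|a_q(x)|\ll\rho\,(x/N)^{\alpha-1}q^{-1+1/(8k)}.
\end{equation}
For fixed $q$ and $x\asymp N$ it yields the asymptotic
$$
a_q(x)=\rho\,\alpha\,(x/N)^{\alpha-1}(b_q+o(1)),\qquad b_q:=\frac1{\phi(q)}\sum_{j\mid q}\mob(q/j)j^{1-\alpha}.
$$
By \eqref{E:dominate}, Lemma~\ref{L:singular} and H\"older's inequality, the terms of \eqref{E:main} with $\max q_i>Q$, together with the region $\min\psi_i\le N/Q$, contribute $O(Q^{-1/(8k)}\rho^kN^d)$. Let first $N$ and then $Q$ tend to infinity. We get the asserted formula, with
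$$
\mathfrak S:=\sum_{\vec q}\fs(\vec q)\prod_ib_{q_i}
$$
in place of $\prod_p\beta_p$.

The density $\nu_p$ is invariant under units and gives mass $p^{-j\alpha}$ to $p^j\mathcal O_p$. Hence its conditional expectation modulo $p^J$ is $\sum_{j\le J}b_{p^j}c_{p^j}$. These expectations converge to $\nu_p$ in $L^k$, so the Euler factor of $\mathfrak S$ at $p$ is $\beta_p$. We have $\beta_p=1+O(p^{-7/4})$ by Lemma~\ref{L:singular}, and $\beta_p\gg1$ because $\nu_p\gg1$. Thus $\mathfrak S\asymp1$. Finally, if $\alpha\to1$ then $b_q\to0$ for each $q>1$, and so $\mathfrak S\to1$. \qed

\subsection{Proof of Theorems~A and~B}

\begin{proof}[Proof of Theorem~A]
For $y>N^{1/4}$ the set $S=S(N,y)$ has positive density and Szemer\'edi's theorem applies, so assume that $y\le N^{1/4}$. Let $E\subset S$ have relative density at least $\delta$. Fix $\theta>0$, small in terms of $\delta$. Let $W=\prod_{p\le w}p^w$, where $w$ is large and for the moment fixed. Choose a prime $M$ with $1-\theta\le WM/N\le1-\theta/2$, and put $I=(N-WM,N]$.

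By Lemma~\ref{L:smooth}(ii), the elements of $S$ that lie outside $I$, or are divisible by $p^w$ for some $p\le w$, form a proportion less than $\delta/2$. So there is a class $b\bmod W$, with $p^w\nmid b$ for all $p\le w$, in which $E\cap I$ has density at least $\delta/2$ relative to $S\cap I$. Choose $b$ so that this class meets $I$ in $\{Wn+b\colon n\in[M]\}$. Identifying $[M]$ with $\Z_M$, define
$$
\nu(n):=\frac{\one_S(Wn+b)}{\rho\,\alpha\,((Wn+b)/N)^{\alpha-1}\prod_{p\le w}\nu_p(b)},\qquad \rho=\frac{\Psi(N,y)}N .
$$

The forms in Theorem~\ref{T:CFZ} are pairwise independent. The cube $[M]^{2k}$ splits into boundedly many convex pieces on which their reductions modulo $M$ are affine. Subdivide further, so that the factors $((Wn+b)/N)^{\alpha-1}$ are nearly constant, and apply Theorem~C. This is allowed because its exponent $\kappa$ does not depend on $L$, and hence not on $W$.

For $p\le w$ the function $\nu_p$ is constant on $b+W\mathcal O_p$, so the local factor cancels against the normalization. For $p>w$ the integer $W$ is a unit of $\mathcal O_p$, and Lemma~\ref{L:singular} shows that the local factor is $1+O_k(p^{-7/4})$. Thus all the required averages are $1+O_k(w^{-3/4})+o(1)$. If $w$ tends to infinity slowly enough, $\nu$ satisfies the hypothesis of Theorem~\ref{T:CFZ}.

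The non-zero values of $\nu$ differ by a factor of at most $2/\theta$. Hence $g(n)=\nu(n)\one_E(Wn+b)$, restricted to a suitable third of $[M]$, has mean $\gg\theta\delta$. Theorem~\ref{T:CFZ} bounds its average over progressions from below by a positive constant. Since $\nu\le N^{1-\alpha+o(1)}$, the trivial progressions contribute $o(1)$. A progression in $\Z_M$ contained in a third of $[M]$ is a progression of integers, and the result follows.
\end{proof}

\begin{proof}[Proof of Theorem~B]
By Lemma~\ref{L:smooth}(i) we have $\alpha\to1$. Expand the $2^s$-th power of the norm in \eqref{E:uniform}. This gives an alternating sum, over the subfamilies of the forms $n+\omega\cdot h$, of normalized counts on one convex set $\Omega\subset[-N,N]^{s+1}$. By Theorem~C each count is $\operatorname{vol}(\Omega)+o(N^{s+1})$. The main terms cancel, and \eqref{E:uniform} follows. Lemma~\ref{L:PET} then shows that the difference of the two ergodic averages tends to $0$. The second average converges by~\cite{W12}.
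\end{proof}

\subsection{Proof of Theorem~\ref{T:semigroup}}
Fix $\theta_1\in(\theta_0,1)$. By Perron's formula, (H) implies the standard estimate
\begin{equation}\label{E:PNT}
\sum_{n\le y}\Lambda(n)\chi(n)n^{-it}\ll\frac{y\,\one_{\chi\text{ principal}}}{1+|t|}+y^{\theta_1}\log^2\big(qy(2+|t|)\big)
\end{equation}
for characters modulo $q$, where $\Lambda$ is the von Mangoldt function. Choose $\ve$ small in terms of $k,\theta_1$, and then $c$ much smaller. Passing to a dyadic interval and changing $y$ and $c$, we may assume that $\CP\subset(y/2,y]$. Put $Q=\exp(y^{\ve/4})$ and $J=\lceil y^{2c}\rceil$.

\emph{Step 1: characters that are nearly trivial on $\CP$.} For primitive $\chi$ let
$$
\mathbb D(\chi,t):=\E_{p\in\CP}\big(1-\Re\chi(p)p^{-it}\big).
$$
Suppose that $J$ pairs $(\chi_j,t_j)$ have $\mathbb D\le1/2$, that their conductors and the $|t_j|$ are at most $\exp(y^\ve)$, and that $|t_i-t_j|\ge1$ whenever $i\ne j$ and $\chi_i=\chi_j$. Hal\'asz's duality argument and \eqref{E:PNT} give
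$$
\frac{J^2|\CP|}4\le\sum_{n\le y}\Lambda(n)\Big|\sum_j\chi_j(n)n^{-it_j}\Big|^2\ll Jy\log y+J^2y^{\theta_1+2\ve},
$$
which is false. So there is no such family.

Call $(\chi,t)$ \emph{exceptional} if the conductor and $|t|$ are at most $Q$ and $\mathbb D(\chi,t)\le y^{-\ve/2}$. Multiply pairs by multiplying the characters, passing to the primitive character, and adding the values of $t$. By the triangle inequality for $|1-\chi(p)p^{-it}|$, applied away from the primes dividing the conductors, a product of at most $J$ exceptional pairs has
$$
\mathbb D\le J^2y^{-\ve/2}+O(y^\ve/|\CP|)\le1/2 .
$$
Taking powers of one pair, we see that every exceptional pair has $|t|\le1$. Also, the sets of products of at most $j$ exceptional characters increase strictly with $j$ until they form a group. Hence the exceptional characters generate a group $\Gamma$ of order less than $J$.

Let $C_1=C_1(k)$ be large, and start with $W=1$. As long as some $\chi\in\Gamma$ has conductor $q\le(yW)^{C_1}$ with $q\nmid W$, replace $W$ by $\operatorname{lcm}(W,q)$. Each step at least doubles the subgroup $\Gamma_W$ of elements whose conductor divides $W$. So the process stops with
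$$
\log(yW)\le(C_1+1)^{\log J/\log 2}\log y\le y^{\ve/8}.
$$
Put $R=(yW)^{C_1}$. Every exceptional character of conductor at most $R$ lies in $\Gamma_W$, and every fixed power of $R$ is $Q^{o(1)}$.

\emph{Step 2: choice of the scale.} Let $f$ be the indicator of the semigroup generated by the primes of $\CP$ that do not divide $W$, and let $\sigma=1-\ve$. Then $\Sigma:=\sum_pf(p)p^{-\sigma}$ lies between $y^{\ve-c}/2$ and $y^\ve$. We use \eqref{E:mellin} and \eqref{E:expansion} with the full series $\CH$. Its Euler product gives
$$
|\CH(\chi,t)|\le Z\exp\Big(-\sum_pf(p)p^{-\sigma}\big(1-\Re\chi(p)p^{-it}\big)\Big).
$$
This is at most $Z/Q$ for non-exceptional pairs with conductor at most $R$ and $|t|\le Q$. For $|t|>Q$ we use the decay of $\widetilde K$. So in both formulas we may restrict to $\chi\in\Gamma_W$ and $|t|\le1$, with an error $O(Zx^{-\ve}Q^{-1/2})$ at the point $x$.

Under the probability measure $f(m)m^{-\sigma}/Z$, the number of prime factors of $m$ has mean and variance $\sim\Sigma$. So at least half the mass has $\log m\asymp\Sigma\log y$. The integral of $\fm_1(x)x^{-\sigma}$ over such a range is therefore $\gg Z$, and there is $x_0$ with
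$$
\log x_0\asymp\Sigma\log y,\qquad \fm_1(x_0)\gg Zx_0^{-\ve}/\log x_0 .
$$
Take $N=\lceil2x_0\rceil$. Then $Q=N^{o(1)}$, $\log N\le y^{2\ve}$ and $\CL\le y$.

For $(b,W)=1$ consider the function
$$
a_1(x):=\sum_{\chi\in\Gamma_W}\overline\chi(b)\int_{-1}^1\widetilde K(t)\CH(\chi,t)x^z\,dt ,
$$
which is real by symmetry. Its average over $b$ is the term with trivial $\chi$, so we can fix $b$ with $a_1(x_0)\gg\CD/\log N$. Since $a_1'(x)\ll J\CD/N$ for $x\asymp N$, we get
\begin{equation}\label{E:positive}
a_1(x)\gg\CD y^{-2\ve}\quad\text{on }I:=[x_0,x_0(1+1/y)].
\end{equation}

\emph{Step 3: the count.} Let $n\in I$ with $n\equiv b\bmod W$, and let $\chi\in\Gamma_W$ have conductor $q$. In \eqref{E:g} only $r$ coprime to $q$ contribute, because $f(j)\ne0$ implies $(j,W)=1$. For such $r$ we have $c_{\chi,r}(n)=\fg(\chi)\overline\chi(n)\chi(r)c_r(n)$. Hence
$$
g_{\chi,t}(n)=n^z\,\overline\chi(b)\,\frac q{\phi(q)}\sum_{r\le R/q,\ (r,q)=1}\frac{c_r(n)}{\phi(r)}\sum_{j\mid r}f(j)\chi(j)j^{-z}\mob(r/j).
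$$
Write $r=r_1r_2$, where $r_1$ is composed of primes dividing $W$ and $(r_2,W)=1$. The factor coming from $r_1$ is $\mob(r_1)^2/\phi(r_1)$. Its sum over $r_1$, multiplied by $q/\phi(q)$, is at most $W/\phi(W)$, with equality if $r_2\le R/W$. It follows that
$$
f_R(n)=\frac W{\phi(W)}\sum_{r\le R,\ (r,W)=1}a_r(n)c_r(n)+O(\CD Q^{-1/2}).
$$
On $I$ the functions $a_r$ satisfy $|a_r|+N|a_r'|\ll J\CD r^{-1+2\ve}$. For $r\le y/2$ only $j=1$ contributes, and so $a_r=a_1\mob(r)/\phi(r)$.

Let $\Omega$ be the set of $(x,h)$ with $h\ge1$ and $x,\,x+(k-1)h\in I$. Its area is $\asymp N^2/y^2$. Let $\mathcal R$ be the class $b\bmod W$. Summing over periods as in \eqref{E:main}, and using Lemma~\ref{L:singular} for the terms with some modulus above $y/2$, we find that $\sum_{(n,h)\in\Omega}\prod_{i<k}(f_R\one_{\mathcal R})(n+ih)$ equals
$$
\frac1{W^2}\Big(\frac W{\phi(W)}\Big)^k\int_\Omega\Big(\mathfrak S_W\prod_{i=0}^{k-1}a_1(x+ih)+O\big((J\CD)^ky^{-1/(8k)}\big)\Big)dx\,dh+O(\CD^kN^2Q^{-1/3}).
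$$
Here
$$
\mathfrak S_W=\prod_{p\nmid W}\E_{n,h\in\Z_p}\prod_{i=0}^{k-1}\frac p{p-1}\one_{p\nmid n+ih}\gg_k1 .
$$
By \eqref{E:positive} the sum is $\gg\CD^kN^2y^{-3}W^{-2}$. Theorem~\ref{T:structure}(iii) lets us replace $f_R$ by $f$ with an error $O(\CD^kN^2y^{C'}R^{-c'})$, where $C',c'$ depend only on $k$. This is negligible if $C_1$ is large enough.

Since $\CD\ge N^{-\ve}$, the semigroup contains at least $N^{3/2}$ progressions in $[N]$. Dividing one of them by $(n,h)$ keeps it in the semigroup, and each resulting progression arises at most $N$ times. Finally, $N^{1/2}\ge\exp(y^c)$. \qed

\end{document}
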